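\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Bl}{B^{\triangleleft}}
\newcommand{\Br}{B^{\triangleright}}
\numberwithin{equation}{section}

\begin{document}

\title{The Erd\H{o}s $B+B+t$ Problem in Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{amenable groups, infinite product sets, Loeb measure, Bohr compactification}

\begin{abstract}
We determine the countable amenable groups in which every set of positive upper Banach density contains a translate of $\{b_ib_j:i<j\}$ for some infinite sequence $(b_n)$. They are exactly the groups for which the squares have positive Haar measure in the Bohr compactification. For a finitely generated group, this says that the proportion of squares in its finite quotients is bounded away from zero. We also find the exact density above which no translation is needed, and characterize the groups in which the sequence can always be taken inside the given set.
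\end{abstract}

\maketitle

\section{Introduction}

Hindman's theorem \cite{hindman} finds an infinite set, together with all of its finite sums, inside one cell of any finite partition of $\N$. In the 1970's Erd\H{o}s asked how much of this survives for sets of positive density. Moreira, Richter and Robertson \cite{MRR} showed that such a set contains $B+C$ with $B$ and $C$ infinite, and the stronger conjecture of Erd\H{o}s was then proved as well:

\begin{thm}[Kra, Moreira, Richter and Robertson \cite{KMRR1}]\label{kmrr}
If $A\subseteq\N$ has positive upper Banach density, then there are an infinite $B\subseteq A$ and an integer $t$ such that $b+b'+t\in A$ for all distinct $b,b'\in B$.
\end{thm}

The statement makes sense in any countably infinite amenable group $G$. Let $d^*(A)$ be the largest value of $m(A)$ as $m$ ranges over the left-invariant means on $G$; this is the left upper Banach density of $A$. For a sequence $B=(b_n)$ of distinct elements, put
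\[\Bl:=\{b_ib_j: i<j\},\qquad \Br:=\{b_jb_i:i<j\}.\]
Say that $G$ has the \emph{Erd\H{o}s property} if every $A\subseteq G$ with $d^*(A)>0$ contains $t\Bl$ for some $t\in G$ and some such $B$. The problem of extending Theorem \ref{kmrr} to amenable groups was posed in \cite[Section 5]{KMRR2}.

The closest earlier result is due to Charamaras and Mountakis \cite{CM}. They proved the Erd\H{o}s property for \emph{square absolutely continuous} groups. These are the groups with two F\o lner sequences such that, whenever $u:G\to[0,1]$ has small averages along the first, $g\mapsto u(g^2)$ has small averages along the second. The class contains the finitely generated virtually nilpotent groups and the abelian groups with $[G:2G]<\infty$. Ackelsberg \cite{ack} showed that the property fails for the remaining abelian groups. Recent work on longer sums \cite{KMRR3,AJS,LS} also concerns abelian groups. Beyond them, Martin-Pizarro and Palac\'in \cite{MPP} have studied infinite product sets model-theoretically. They observe that an analog of Theorem \ref{kmrr}, for certain amenable groups whose squares are syndetic, would follow from a positivity statement which they leave open.

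In this paper we give a necessary and sufficient condition, valid for every countable amenable group. A \emph{compactification} of $G$ is a compact metrizable group $K$ with a homomorphism $\beta:G\to K$ whose image is dense. Write $\Sq(H):=\{h^2:h\in H\}$, let $\lambda_K$ be the Haar probability measure, and set
\[\sigma(G):=\inf_K\lambda_K(\Sq(K)),\]
where $K$ ranges over the compactifications of $G$. Equivalently, $\sigma(G)$ is the Haar measure of the set of squares in the Bohr compactification.

\begin{thm}\label{main}
For a countably infinite amenable group $G$, the following are equivalent:
\begin{enumerate}
\item $\sigma(G)>0$;
\item $G$ has the Erd\H{o}s property;
\item there is an $\epsilon>0$ such that every $A$ with $d^*(A)>1-\epsilon$ contains a set of the form $t\Bl r$ or $t\Br r$, with $t,r\in G$.
\end{enumerate}
\end{thm}

The value of $\sigma(G)$ also has a combinatorial meaning.

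\begin{thm}\label{threshold}
For a countably infinite amenable group $G$,
\[\sup\{d^*(A): A\text{ contains no set of the form }\Bl\}=1-\sigma(G).\]
\end{thm}

In Theorem \ref{kmrr} the set $B$ lies inside $A$. In general this is a strictly stronger requirement. Call squaring on $K$ \emph{nonsingular} if $\{\theta:\theta^2\in Z\}$ is null for every null Borel set $Z\subseteq K$.

\begin{thm}\label{inside}
For a countably infinite amenable group $G$, the following are equivalent:
\begin{enumerate}
\item squaring is nonsingular on every compactification of $G$;
\item every $A$ with $d^*(A)>0$ contains a set of the form $B\cup t\Bl$.
\end{enumerate}
\end{thm}

It follows that the Erd\H{o}s property holds whenever the squares of $G$ have positive upper Banach density. Even this is not necessary: the property holds in $A_5\wr\Z$, where the squares have density zero. On the other hand, it fails in the lamplighter group and in the Baumslag--Solitar group $BS(1,2)$, both of which are finitely generated.

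Our method can be phrased in the framework of Goldbring and Towsner \cite{GT}, which builds on work of Hrushovski \cite{hrushovski}. One passes to an ultrapower, where a measure on definable sets becomes countably additive. One allows sets to be defined by conditions on the measures of other sets, so that these too can be measured. A binary relation then splits into a part measurable with respect to rectangles (the algebra $\mathcal B_{2,1}$ of \cite{GT}) and a part which no rectangle detects. For the relation $xy\in A$, the first part has the form $\varphi(\beta(x)\beta(y))$ for a measurable function $\varphi$ on a compactification. We are looking for an infinite clique of this relation, so we need information near the diagonal, where the function reads $\varphi(\theta^2)$. This is meaningful only where squaring is nonsingular. Theorem \ref{main} says that there is no other obstruction.

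Several ingredients have precedents. Loeb measure was applied to Erd\H{o}s's sumset problem in \cite{DGJLLM}. The splitting into compact and weakly mixing parts is classical, and was applied to that problem in \cite{MRR,host}. The induction in Section \ref{sec:build} is a two-variable relative of the progressive measures of \cite{KMRR3}, and the weight $\varphi(\theta^2)$ already appears in the measures built in \cite{KMRR1,CM}. Our counterexamples follow the idea, due to Straus and used in \cite{ack}, of deleting a small set for each translate. What we add is a proof that needs no hypothesis on how squaring acts on F\o lner sets, a comparison between the measure of the squares and the measure of their roots (Proposition \ref{roots}), and the matching converse.

Section \ref{sec:squares} studies squaring on compactifications, and Section \ref{sec:loeb} sets up the measure and the splitting. In Section \ref{sec:build} we construct product sets, and in Section \ref{sec:avoid} we construct dense sets which avoid them. Section \ref{sec:applications} deduces the three theorems, gives the criterion for finitely generated groups, and works out the examples.

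Throughout, $G$ is a countably infinite amenable group, means and F\o lner sequences are left-invariant, and $B$ denotes a sequence of distinct elements. We write $\lambda$ for $\lambda_K$, and $m_b(u(b))$ for the mean of a bounded function $u$. Every finite subset of $G$ has mean zero.

\section{Squares in Compactifications}\label{sec:squares}

Fix a compactification $(K,\beta)$. A Borel probability measure on $K$ which is left-invariant under the dense subgroup $\beta(G)$ must be $\lambda$. Hence, for every continuous $F$ on $K$, every mean $m$ and every F\o lner sequence $(\Phi_n)$,
\begin{equation}\label{equi}
m(F\circ\beta)=\lim_{n\to\infty}\frac1{|\Phi_n|}\sum_{g\in\Phi_n}F(\beta(g))=\int F\,d\lambda.
\end{equation}

By the Peter--Weyl theorem, $K$ has a decreasing sequence of closed normal subgroups $N_n$, with trivial intersection, such that each $K_n:=K/N_n$ is a closed subgroup of a finite-dimensional unitary group. Each $K_n$ is again a compactification; we call such compactifications \emph{linear}. If $E\subseteq K$ is closed then $E=\bigcap_nEN_n$. Applying this to the compact set $\Sq(K)$ gives
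\begin{equation}\label{limit}
\lambda_K(\Sq(K))=\lim_{n\to\infty}\lambda_{K_n}(\Sq(K_n)).
\end{equation}

\begin{lemma}\label{attained}
Some compactification $K$ satisfies $\lambda(\Sq(K))=\sigma(G)$.
\end{lemma}
\begin{proof}
Choose compactifications $L_n$ with $\lambda_{L_n}(\Sq(L_n))\to\sigma(G)$, and let $K$ be the closure of the image of $G$ in $\prod_nL_n$. Each projection $K\to L_n$ is onto, so it preserves Haar measure, and it sends squares to squares.
\end{proof}

We use the Tits alternative in the following form \cite[Theorem 1]{tits}: a subgroup of $GL_d(\mathbb C)$ either contains a nonabelian free group or has a solvable subgroup of finite index.

\begin{lemma}\label{torus}
If $K$ is linear, then its identity component $T$ is a torus of finite index.
\end{lemma}
\begin{proof}
A compact Lie group has finitely many components. The amenable group $\beta(G)$ has no nonabelian free subgroup, so it has a solvable subgroup of finite index. The closure of that subgroup is solvable and of finite index in $K$, so it contains $T$. A compact connected solvable Lie group is a torus.
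\end{proof}

In this situation, each $g\in K$ gives an endomorphism $e_g(x):=g^{-1}xgx$ of $T$. It depends only on the component $gT$, and
\begin{equation}\label{square}
(gx)^2=g^2e_g(x)\qquad(x\in T).
\end{equation}
Call $gT$ \emph{regular} if $e_g$ is onto. If $gT$ is not regular, then $e_g(T)$ is a proper subtorus, so the squares of the elements of $gT$ form a null set. Thus $\Sq(K)$ is, up to a null set, the union of the components $g^2T$ with $gT$ regular.

\begin{prop}\label{roots}
For every compactification $K$ and every Borel set $E\subseteq K$,
\[\lambda\{\theta:\theta^2\in E\}\geq\lambda(E\cap\Sq(K)).\]
\end{prop}
\begin{proof}
Suppose first that $K$ is linear. A surjective endomorphism of $T$ preserves Haar measure. So, by \eqref{square}, if $gT$ is regular then squaring carries $\lambda|_{gT}$ to $\lambda|_{g^2T}$. The inequality follows from the description of $\Sq(K)$ above.

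Now let $K$ be arbitrary and $E$ closed, and let $E_n$ be the image of $E$ in $K_n$. By the linear case,
\[\lambda\{\theta:\theta^2\in EN_n\}\geq\lambda_{K_n}(E_n\cap\Sq(K_n))\geq\lambda(E\cap\Sq(K)).\]
The sets on the left decrease to $\{\theta:\theta^2\in E\}$, which proves the inequality for closed $E$. Inner regularity of $\lambda$ extends it to Borel sets.
\end{proof}

\begin{cor}\label{theta}
There are a Borel set $\Theta\subseteq K$ and a nonnegative $\kappa\in L^1(\lambda)$ such that $\kappa\geq 1$ almost everywhere on $\Sq(K)$ and, for every bounded Borel function $F$,
\begin{equation}\label{change}
\int_\Theta F(\eta^2)\,d\lambda(\eta)=\int F\kappa\,d\lambda.
\end{equation}
In particular $\lambda(\Theta)\geq\sigma(G)$. If squaring is nonsingular on $K$, we may take $\Theta=K$.
\end{cor}
\begin{proof}
Let $\nu$ be the image of $\lambda$ under squaring. By the Lebesgue decomposition, there is a $\lambda$-null Borel set $Z$ such that the restriction of $\nu$ to $K\setminus Z$ has a density $\kappa$ with respect to $\lambda$. In the nonsingular case take $Z=\emptyset$. Then \eqref{change} holds with $\Theta:=\{\eta:\eta^2\notin Z\}$. For every Borel set $E$, Proposition \ref{roots} gives
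\[\int_E\kappa\,d\lambda=\nu(E\setminus Z)\geq\lambda(E\cap\Sq(K)).\]
This is the lower bound on $\kappa$. Taking $F=1$ in \eqref{change} gives the bound on $\lambda(\Theta)$.
\end{proof}

\section{The Loeb Measure on an Ultrapower}\label{sec:loeb}

Fix $A\subseteq G$. The invariant means form a weak$^*$ compact convex set, so $d^*(A)$ is attained at an extreme point. Fix an extreme invariant mean $m$ with $m(A)=d^*(A)$.

Let $\U$ be a nonprincipal ultrafilter on $\N$, and let $\Omega:=G^\N/\U$. We name every subset $C$ of $G$ by a predicate, and write $C^*$ for its interpretation in $\Omega$. In particular, any set of parameters picked out by a condition on measures is again named. Put $\mu(C^*):=m(C)$.

This is a premeasure. Indeed, suppose that $C^*$ is covered by sets $C_1^*,C_2^*,\ldots$ but not by finitely many of them. Choose $g_n\in C\setminus(C_1\cup\cdots\cup C_n)$. Then $[g_n]_\U$ lies in $C^*$ and in no $C_i^*$, a contradiction. Therefore $\mu$ extends uniquely to a probability measure on the $\sigma$-algebra generated by the sets $C^*$, as in \cite[Section 3]{GT}. The group $G$ acts on $\Omega$ by left multiplication and preserves $\mu$. Let $\pi$ be the unitary representation on $L^2(\mu)$ given by $(\pi(g)h)(y):=h(g^{-1}y)$.

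For a bounded function $u$ on $G$, put $u^*([g_n]_\U):=\lim_\U u(g_n)$. Uniform approximation by simple functions shows that $u^*$ is measurable and $\int u^*\,d\mu=m(u)$. Likewise, a compactification $(K,\beta)$ gives a map
\[\beta^*:\Omega\to K,\qquad \beta^*([g_n]_\U):=\lim_\U\beta(g_n).\]
It satisfies $\beta^*(gy)=\beta(g)\beta^*(y)$. Since $F\circ\beta^*=(F\circ\beta)^*$ for continuous $F$, it is measurable, and by \eqref{equi} it carries $\mu$ to $\lambda$.

\begin{df}
For $C\subseteq G$, the \emph{density of $C$ over $K$} is a Borel function $\psi_C:K\to[0,1]$ such that, for every bounded Borel $F$,
\[\int_{C^*}F\circ\beta^*\,d\mu=\int\psi_CF\,d\lambda.\]
\end{df}

It exists by the Radon--Nikodym theorem, and $\int\psi_C\,d\lambda=m(C)$.

\begin{lemma}\label{ergodic}
Every $\pi$-invariant element of $L^2(\mu)$ is constant.
\end{lemma}
\begin{proof}
Otherwise there is a set $E$, invariant up to null sets, with $0<\mu(E)<1$. Conditioning on $E$ and on its complement expresses $m$ as a proper convex combination of two invariant means. By extremality, $\mu(C^*\mid E)=\mu(C^*)$ for all $C$. By uniqueness of the extension, $\mu(\,\cdot\mid E)=\mu$, which is false at $E$.
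\end{proof}

\begin{thm}\label{split}
There is a compactification $(K,\beta)$ such that, with $\varphi:=\psi_A$ and $f:=1_{A^*}-\varphi\circ\beta^*$, every $h\in L^2(\mu)$ satisfies
\[m_b\left(|\langle f,\pi(b)h\rangle|^2\right)=0.\]
\end{thm}
\begin{proof}
Let $H$ be the closed span of the finite-dimensional invariant subspaces of $L^2(\mu)$. The projection $f_0$ of $1_{A^*}$ to $H$ lies in the closed span of countably many such subspaces $V_1,V_2,\ldots$. Arrange an orthonormal basis of $V_i$ as a function $v_i:\Omega\to\mathbb C^{d_i}$. There is then a homomorphism $\rho_i:G\to U(d_i)$ such that, for each $g$, we have $v_i(gy)=\rho_i(g)v_i(y)$ almost everywhere.

Let $\beta:=(\rho_i)_i$, let $K$ be the closure of $\beta(G)$ in $\prod_iU(d_i)$, and let $p_i:K\to U(d_i)$ be the projection. The function $y\mapsto p_i(\beta^*(y))^{-1}v_i(y)$ is invariant, hence constant by Lemma \ref{ergodic}. So each $V_i$, and therefore $f_0$, lies in
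\[H':=\{F\circ\beta^*:F\in L^2(\lambda)\}.\]
By the Peter--Weyl theorem $H'\subseteq H$. Thus $f_0$ is also the projection of $1_{A^*}$ to $H'$, which is $\varphi\circ\beta^*$. It follows that $f$ is orthogonal to $H$.

Given $h$, define a bounded positive operator $S$ on $L^2(\mu)$ by
\[\langle Su,u'\rangle:=m_b\left(\langle u,\pi(b)h\rangle\langle\pi(b)h,u'\rangle\right).\]
Left invariance of $m$ shows that $S$ commutes with $\pi$. By Bessel's inequality, $\sum_i\langle Su_i,u_i\rangle\leq\|h\|^2$ for every finite orthonormal family $(u_i)$, so $S$ is compact. Its eigenspaces for nonzero eigenvalues are finite-dimensional and invariant, so they lie in $H$. Hence $\langle Sf,f\rangle=0$, as required.
\end{proof}

\begin{rmk}
The theorem says that $f(xy)$ has mean zero on every rectangle, when we integrate first in $y$ and then in $x$. So $\varphi(\beta(x)\beta^*(y))$ plays the role of the conditional expectation of the relation $xy\in A$ on $\mathcal B_{2,1}$.
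\end{rmk}

\section{Constructing Product Sets}\label{sec:build}

Keep $A$ and $m$ as above. Take $K$, $\varphi$ and $f$ from Theorem \ref{split}, and take $\Theta$ and $\kappa$ from Corollary \ref{theta}. Densities are over $K$, and integrals over $K$ are with respect to $\lambda$. For $k\in K$, define $w_k:K\to[0,1]$ by
\[w_k(\eta):=1_\Theta(\eta)\,\varphi(k\eta^2).\]

\begin{lemma}\label{continuous}
The map $k\mapsto w_k$ is continuous from $K$ to $L^1(\lambda)$.
\end{lemma}
\begin{proof}
By \eqref{change}, for every $M>0$,
\begin{align*}
\|w_k-w_{k'}\|_1&=\int|\varphi(kz)-\varphi(k'z)|\,\kappa(z)\,dz\\
&\leq M\int|\varphi(kz)-\varphi(k'z)|\,dz+\int_{\{\kappa>M\}}\kappa.
\end{align*}
The last term is small when $M$ is large. For fixed $M$, the first term tends to $0$ as $k'\to k$, because translation is continuous in $L^1(\lambda)$.
\end{proof}

\begin{df}
Let $t\in G$. A set $C\subseteq G$ is \emph{$t$-wide} if $\int\psi_C\,w_{\beta(t)}>0$.
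\end{df}

We will choose $b_1,b_2,\ldots$ one at a time, keeping the set of remaining candidates $t$-wide. The next lemma is the inductive step.

\begin{lemma}\label{step}
If $C$ is $t$-wide, then there are infinitely many $b\in C$ such that $C\cap(tb)^{-1}A$ is $t$-wide.
\end{lemma}
\begin{proof}
Write $\tau:=\beta(t)$, $\psi:=\psi_C$ and $h:=1_{C^*}\cdot(w_\tau\circ\beta^*)$. For $b\in G$, set
\[R(b):=\int h(y)\,1_{A^*}(tby)\,d\mu(y).\]
Then $0\leq R\leq1$, and $C\cap(tb)^{-1}A$ is $t$-wide exactly when $R(b)>0$. Since finite sets have mean zero, it suffices to show that $m(1_CR)>0$.

Substituting $1_{A^*}=\varphi\circ\beta^*+f$ gives
\[R(b)=R_0(\beta(b))+\langle f,\pi(tb)h\rangle,\]
where
\[R_0(\theta):=\int\psi(\eta)\,w_\tau(\eta)\,\varphi(\tau\theta\eta)\,d\eta.\]
By Theorem \ref{split}, left invariance and Cauchy--Schwarz, the absolute value of $\langle f,\pi(tb)h\rangle$ has mean zero in $b$. The function $R_0$ is continuous, again by continuity of translation. Consequently
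\begin{align*}
m(1_CR)&=\int_{C^*}R_0\circ\beta^*\,d\mu\\
&=\iint\psi(\theta)\,\psi(\eta)\,w_\tau(\eta)\,\varphi(\tau\theta\eta)\,d\eta\,d\theta.
\end{align*}
Apply Fubini's theorem and substitute $\theta=u\eta$. Since $w_\tau$ vanishes outside $\Theta$, we obtain $m(1_CR)=\int I(u)\,du$, where
\[I(u):=\int\psi(u\eta)\,\psi(\eta)\,w_\tau(\eta)\,w_{\tau u}(\eta)\,d\eta\geq0.\]
All four factors take values in $[0,1]$, so
\[|I(u)-I(1)|\leq\int|\psi(u\eta)-\psi(\eta)|\,d\eta+\|w_{\tau u}-w_\tau\|_1.\]
By Lemma \ref{continuous}, this tends to $0$ as $u\to1$. Since $C$ is $t$-wide, $I(1)=\int(\psi w_\tau)^2>0$. Thus $I$ is positive on a neighborhood of the identity, and $m(1_CR)>0$.
\end{proof}

\begin{prop}\label{sequence}
If $C$ is $t$-wide, then there is a sequence $B$ in $C$ with $t\Bl\subseteq A$.
\end{prop}
\begin{proof}
Set $C_0:=C$. Given a $t$-wide set $C_{n-1}$, use Lemma \ref{step} to choose $b_n\in C_{n-1}\setminus\{b_1,\ldots,b_{n-1}\}$ such that $C_n:=C_{n-1}\cap(tb_n)^{-1}A$ is $t$-wide. If $i<j$, then $b_j\in C_{j-1}\subseteq C_i\subseteq(tb_i)^{-1}A$, so $tb_ib_j\in A$.
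\end{proof}

It remains to start the induction.

\begin{lemma}\label{start}
\leavevmode
\begin{enumerate}
\item If $d^*(A)>0$ and $\int_\Theta\psi_C>0$, then $C$ is $t$-wide for some $t\in G$.
\item If $d^*(A)>1-\sigma(G)$, then $G$ is $1$-wide.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $J(k):=\int\psi_C\,w_k$. This is continuous by Lemma \ref{continuous}, and Fubini's theorem gives
\[\int J(k)\,dk=\int\varphi\cdot\int_\Theta\psi_C=d^*(A)\int_\Theta\psi_C>0.\]
So $J$ is positive on a nonempty open set, and this set meets $\beta(G)$.

For (2), note that $\psi_G=1$ almost everywhere. By Corollary \ref{theta},
\[\int w_1=\int\varphi\kappa\geq\int_{\Sq(K)}\varphi\geq d^*(A)-\bigl(1-\lambda(\Sq(K))\bigr)>0.\qedhere\]
\end{proof}

\section{Avoiding Product Sets}\label{sec:avoid}

We now go in the other direction, from a compact subset of a compactification to a dense subset of $G$. The compact set may have empty interior, so its preimage under $\beta$ may be empty. We use preimages of shrinking neighborhoods instead.

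\begin{prop}\label{avoid}
Let $(K,\beta)$ be a compactification, $D\subseteq K$ a nonempty compact set, and $(\Phi_n)$ a F\o lner sequence. There is a set $A\subseteq G$ with
\[d^*(A)\geq\liminf_{n\to\infty}\frac{|A\cap\Phi_n|}{|\Phi_n|}\geq\lambda(D)\]
and the following property. If $A$ contains $t\Bl r$ or $t\Br r$, then there is a $\theta\in K$ with $\beta(t)\theta^2\beta(r)\in D$. If $A$ also contains $B$, then we may take $\theta\in D$.
\end{prop}
\begin{proof}
Let $U_s$ be the open $1/s$-neighborhood of $D$. By \eqref{equi}, for each $s$,
\[\liminf_{n\to\infty}\frac{|\Phi_n\cap\beta^{-1}(U_s)|}{|\Phi_n|}\geq\lambda(D).\]
The same inequality therefore holds with $s$ replaced by $s(n)$, provided that $s(n)\to\infty$ slowly enough. Set
\[A:=\bigcup_n\left(\Phi_n\cap\beta^{-1}(U_{s(n)})\right).\]
This has the stated lower density. An ultralimit of the averages over $\Phi_n$ is an invariant mean, so $d^*(A)$ is at least as large.

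For each $s$, all but finitely many elements of $A$ are mapped into $U_s$. Hence
\begin{equation}\label{limitpoints}
\text{if $a_1,a_2,\ldots\in A$ are distinct and $\beta(a_j)\to z$, then $z\in D$.}
\end{equation}
Suppose that $t\Bl r\subseteq A$. Passing to a subsequence, we may assume that $\beta(b_n)\to\theta$. For fixed $i$, the elements $tb_ib_jr$ with $j>i$ are distinct, so \eqref{limitpoints} gives $\beta(t)\beta(b_i)\theta\beta(r)\in D$. Letting $i\to\infty$ gives $\beta(t)\theta^2\beta(r)\in D$. The argument for $t\Br r$ is the same, with $\theta$ and $\beta(b_i)$ interchanged. If $B$ lies in $A$, then \eqref{limitpoints} also gives $\theta\in D$.
\end{proof}

\section{The Main Theorems and Applications}\label{sec:applications}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
$(1)\Rightarrow(2)$: Let $d^*(A)>0$, and adopt the notation of Section \ref{sec:build}. We have $\int_\Theta\psi_G=\lambda(\Theta)\geq\sigma(G)>0$. By Lemma \ref{start}(1), $G$ is $t$-wide for some $t$, and Proposition \ref{sequence} applies.

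$(2)\Rightarrow(3)$: Take $\epsilon=1$ and $r=1$.

$(3)\Rightarrow(1)$: Suppose that $\sigma(G)=0$. By Lemma \ref{attained}, $\Sq(K)$ is null in some compactification $K$. Since $G$ is countable, $\beta(G)\Sq(K)\beta(G)$ is also null. Given $\epsilon>0$, choose a nonempty compact set $D$ disjoint from it with $\lambda(D)>1-\epsilon$. The set supplied by Proposition \ref{avoid} has $d^*(A)>1-\epsilon$ and contains no $t\Bl r$ or $t\Br r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
If $d^*(A)>1-\sigma(G)$, then $A$ contains some $\Bl$, by Lemma \ref{start}(2) and Proposition \ref{sequence}. This gives the upper bound. For the lower bound we may assume that $\sigma(G)<1$. Take $K$ as in Lemma \ref{attained}, and apply Proposition \ref{avoid} to compact sets $D\subseteq K\setminus\Sq(K)$ of measure arbitrarily close to $1-\sigma(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inside}]
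$(1)\Rightarrow(2)$: Let $d^*(A)>0$. In Section \ref{sec:build} we may take $\Theta=K$, and then $\int_\Theta\psi_A=d^*(A)>0$. So $A$ is $t$-wide for some $t$, and we apply Proposition \ref{sequence} with $C=A$.

$(2)\Rightarrow(1)$: Suppose that $Z$ is a null Borel subset of a compactification $K$, and that $E:=\{\theta:\theta^2\in Z\}$ has positive measure. Choose a compact set $D\subseteq E\setminus\beta(G)Z$ of positive measure, and take $A$ from Proposition \ref{avoid}. Then $d^*(A)>0$. If $B\cup t\Bl\subseteq A$, we obtain $\theta\in D$ with $\beta(t)\theta^2\in D$. But $\theta\in E$, so $\beta(t)\theta^2\in\beta(G)Z$, a contradiction.
\end{proof}

\begin{cor}\label{densesquares}
We have $\sigma(G)\geq d^*(\Sq(G))$. In particular, if the squares of $G$ have positive upper Banach density, for instance if they are syndetic, then $G$ has the Erd\H{o}s property.
\end{cor}
\begin{proof}
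Let $m$ be an invariant mean and $K$ a compactification. If $F\geq1_{\Sq(K)}$ is continuous, then $m(\Sq(G))\leq\int F\,d\lambda$ by \eqref{equi}. Since $\Sq(K)$ is closed, the infimum of these integrals is $\lambda(\Sq(K))$.
\end{proof}

\begin{cor}
Suppose that every element of $G$ is a square, as happens when every element has odd order. Then every $A$ with $d^*(A)>0$ contains a set of the form $\Bl$, and also a set of the form $B\cup t\Bl$.
\end{cor}
\begin{proof}
Here $\Sq(K)=K$ for every compactification, so $\sigma(G)=1$. By Proposition \ref{roots}, the image of $\lambda$ under squaring dominates $\lambda$, and so equals it. Apply Theorems \ref{threshold} and \ref{inside}.
\end{proof}

\subsection{Finitely Generated Groups}

For finitely generated groups, the criterion can be checked by counting in finite groups.

\begin{thm}\label{fg}
If $G$ is finitely generated, then
\[\sigma(G)=\inf\left\{\frac{|\Sq(Q)|}{|Q|}:Q\text{ is a finite quotient of }G\right\}.\]
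Thus $G$ has the Erd\H{o}s property if and only if this infimum is positive.
\end{thm}
\begin{proof}
Finite quotients are compactifications, which gives $\leq$. For the reverse inequality, by \eqref{limit} it suffices to treat a linear compactification $K$. Let $T$ be its identity component, and put $\Gamma:=\beta(G)$ and $\Lambda:=\Gamma\cap T$. Then $\Gamma/\Lambda\cong K/T$, and $\Lambda$ is a finitely generated abelian group which is dense in $T$. For $N\geq1$, let $\Lambda^N$ be its subgroup of $N$-th powers, and consider the finite quotient $Q_N:=\Gamma/\Lambda^N$.

Let $g\in\Gamma$. If $gT$ is regular, the squares of the elements of $g\Lambda$ lie in $g^2\Lambda$. The cosets arising in this way make up a proportion $\lambda(\Sq(K))$ of $Q_N$.

If $gT$ is not regular, then $e_g(\Lambda)$ has infinite index in $\Lambda$. Otherwise its closure $e_g(T)$ would have finite index in the connected group $T$, and so would equal $T$. Hence $\Lambda/e_g(\Lambda)$ maps onto $\Z$, and $e_g(\Lambda)\Lambda^N$ has index at least $N$ in $\Lambda$. By \eqref{square}, the squares of the elements of $g\Lambda$ give at most $|\Lambda/\Lambda^N|/N$ elements of $Q_N$.

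Summing over the cosets of $\Lambda$, we find that
\[\frac{|\Sq(Q_N)|}{|Q_N|}\leq\lambda(\Sq(K))+\frac1N.\]
Now let $N\to\infty$.
\end{proof}

\subsection{Examples}

\begin{ex}
The lamplighter group $(\Z/2)\wr\Z$ and the group $BS(1,2)=\Z[1/2]\rtimes\Z$ do not have the Erd\H{o}s property.

For $n\geq1$, put
\[a_n:=\frac1n\sum_{j=1}^n2^{-\gcd(j,n)}.\]
The number $\gcd(j,n)$ is at least the number of primes dividing both $j$ and $n$. For uniform $j$, divisibility by the different primes dividing $n$ gives independent events. So $a_n\leq\prod_{p\mid n}(1-\frac1{2p})$, which tends to $0$ as $n$ runs through the factorials.

The lamplighter group maps onto $R\rtimes\Z/n$, where $R=\mathbb F_2[X]/(X^n-1)$. There $(v,j)^2=((1+X^j)v,2j)$, and the ideal $(1+X^j)R$ has index $2^{\gcd(j,n)}$. The proportion of squares is therefore at most $a_n$.

The group $BS(1,2)$ maps onto $\Z/(2^n-1)\rtimes\Z/n$, where $(v,j)^2=((1+2^j)v,2j)$. Let $2^c$ be the largest power of $2$ dividing $n$. If $2^c\nmid j$ and $d=\gcd(j,n)$, then $j/d$ is odd and $n/d$ is even. So $2^d+1$ divides both $2^j+1$ and $2^n-1$. The proportion of squares is therefore at most $a_n+2^{-c}$, which also tends to $0$ along the factorials.

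In both cases $\sigma(G)=0$. By Theorem \ref{main}, these groups contain sets of density arbitrarily close to $1$ with no subset of the form $t\Bl r$ or $t\Br r$.
\end{ex}

\begin{ex}
The group $G=A_5\wr\Z$ satisfies the conditions of Theorems \ref{main} and \ref{inside}, although $d^*(\Sq(G))=0$. In particular it is not square absolutely continuous, as one sees by taking $u=1_{\Sq(G)}$ in the definition.

Let $L=\bigoplus_\Z A_5$ be the base group. A normal subgroup of $L$ is the sum of a subfamily of the factors, so a normal subgroup of $G$ contained in $L$ is trivial or equal to $L$. By Lemma \ref{torus}, the image of $G$ in a linear compactification is virtually abelian, and $L$ is not. So $L$ maps trivially to every linear compactification, and hence to every compactification $K$. Thus $K$ is a compactification of $\Z$. Squaring is then a homomorphism onto an open subgroup of index at most $2$, so it is nonsingular, and $\sigma(G)=1/2$.

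To compute the density of the squares, fix $N$, and let $F\leq L$ consist of the functions supported on $\{1,\ldots,N\}$. For $n\neq0$, an element $(h,2n)$ is a square exactly when $h(z)=v(z)v(z-n)$ for some finitely supported $v$. Given $z_0$, the values of $h$ at the other points of $z_0+n\Z$ determine $v$ on this residue class, by solving inwards from both ends. They therefore determine $h(z_0)$. If $|n|\geq N$, the points $1,\ldots,N$ lie in distinct residue classes, so the coset $F\cdot(h,2n)$ contains at most one square. Elements with odd second coordinate are not squares, and each fiber of $G\to\Z$ has mean zero. Averaging over left translation by $F$ gives $m(\Sq(G))\leq60^{-N}$ for every invariant mean $m$ and every $N$.
\end{ex}

\begin{ex}
The conditions in Theorems \ref{main} and \ref{inside} are different. In the infinite dihedral group the squares form a subgroup of index $4$, so the Erd\H{o}s property holds. But $O(2)$ is a compactification, and half of its elements are reflections, whose square is the identity. Hence some set of positive density contains no $B\cup t\Bl$.
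\end{ex}

\begin{rmk}
Our positive results concern products of two elements taken in one order. For ordered products of $k\geq3$ elements, iterating the limit argument of Proposition \ref{avoid} shows that the $k$-th powers must have positive measure in every compactification. We do not know whether that condition is sufficient.
\end{rmk}

\end{document}
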